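\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Dive}{Div}
\DeclareMathOperator{\tr}{tr}
\def\fin{f_{\textnormal{in}}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Id{\mathrm{Id}}
\def\cT{\mathcal{T}}
\def\cL{\mathcal{L}}
\def\vv{\langle v\rangle}

\title[The inhomogeneous isotropic Landau equation]{Global smooth solutions for the inhomogeneous isotropic Landau--Coulomb equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the spatially inhomogeneous isotropic Landau equation with Coulomb potential has a unique global smooth solution for every non-negative Schwartz datum on $\T^3\times\R^3$. No smallness, symmetry, or absence of vacuum is assumed. The proof rests on two inequalities. An isoperimetric inequality shows that the $L^p$ norms decrease for $p\leq 5+2\sqrt6$. A space-time Poincar\'e inequality, obtained from compensated integrability, makes Moser's iteration possible without pointwise bounds on the diffusion coefficient. The second inequality also applies to the Landau--Coulomb equation itself, where it gives a continuation criterion requiring only finite integrability in the position variable.
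\end{abstract}

\maketitle

\section{Introduction and main results}

This paper is about the kinetic equation
\begin{align}\label{eqn:iso}
\partial_t f+v\cdot\nabla_x f=\dive_v\int_{\R^3}\frac{f(w)\nabla_v f(v)-f(v)\nabla_w f(w)}{4\pi|v-w|}\;dw
\end{align}
for a density $f(t,x,v)\geq0$, with $(x,v)\in\Omega:=\T^3\times\R^3$. On the right hand side $t$ and $x$ are parameters. Equation \eqref{eqn:iso} is the isotropic counterpart of the Landau equation with Coulomb potential,
\begin{align}\label{eqn:Landau}
\partial_t f+v\cdot\nabla_x f=\dive_v\int_{\R^3}\mathbb{P}(v-w)\frac{f(w)\nabla_v f(v)-f(v)\nabla_w f(w)}{8\pi|v-w|}\;dw,
\end{align}
where $\mathbb{P}(z)=\Id-z\otimes z/|z|^2$. The two equations have the same scaling, and in both a nonlocal diffusion competes with the reaction term $f^2$. Unlike \eqref{eqn:Landau}, equation \eqref{eqn:iso} does not conserve energy.

The isotropic collision operator goes back to Krieger and Strain \cite{KS}, and its global regularity theory has so far dealt with solutions that do not depend on $x$. Radially decreasing solutions were studied in \cite{KS,GKS} with a weakened reaction term, and in \cite{GG16} with the full one. Gualdani and Guillen \cite{GG22} removed the symmetry assumption for the less singular kernels $|v-w|^{2+\gamma}$ with $\gamma_*<\gamma\leq-2$, where $\gamma_*\approx-2.458$. They deduced from Hardy's inequality that the $L^p$ norms decrease for $1\leq p\leq(3+\gamma)/(-2-\gamma)$. This range is empty in the Coulomb case $\gamma=-3$. That case was settled by Bowman and Ji \cite{BJ}, using the Fisher information method of Guillen and Silvestre \cite{GS}.

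The monotonicity of the Fisher information does not survive the addition of the transport term. The $L^p$ norms, however, are preserved by transport. We return to the $L^p$ approach of \cite{GG22} and use it to solve the inhomogeneous problem in the Coulomb case.

Let $\mathcal S$ be the space of smooth functions on $\Omega$ whose derivatives of all orders decay faster than any power of $\vv:=(1+|v|^2)^{1/2}$. A \emph{smooth solution} on $[0,T)$ is a non-negative solution in $C^\infty([0,T);\mathcal S)$.

\begin{theorem}\label{thm:main}
Let $\fin\in\mathcal S$ be non-negative.
\begin{enumerate}
\item Equation \eqref{eqn:iso} has a unique smooth solution $f$ on $[0,\infty)$ with $f(0)=\fin$.
\item The norm $\|f(t)\|_{L^p(\Omega)}$ does not increase if $1\leq p\leq p_*:=5+2\sqrt6$. If $1<p<p_*$, then
\begin{align*}
\|f(t)\|_{L^p(\Omega)}\leq C(p)\|\fin\|_{L^1(\Omega)}^{1/p}\;t^{-1+1/p}\qquad\text{for all }t>0.
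\end{align*}
\end{enumerate}
\end{theorem}

A large part of the proof does not use isotropy. For \eqref{eqn:Landau} it gives the following conditional result.

\begin{theorem}\label{thm:Landau}
Let $f$ be a smooth solution of \eqref{eqn:Landau} on $[0,T)$, with $T<\infty$, such that
\begin{align}\label{eqn:criterion}
\int_0^T\int_{\T^3}\|\vv^3f(t,x,\cdot)\|_{L^9(\R^3)}^{16}\;dxdt<\infty.
\end{align}
Then $\vv^mf$ is bounded on $[0,T)\times\Omega$ for every $m$.
\end{theorem}

By the continuation criterion in \cite{HST20}, such a solution extends past $T$. Condition \eqref{eqn:criterion} holds, for example, if $\vv^4f\in L^{16}((0,T)\times\Omega)$. We do not expect these exponents to be optimal.

Let us fix some notation. We write $\cT:=\partial_t+v\cdot\nabla_x$, and the symbols $\nabla$, $\dive$, $\Delta$, $D^2$, $*$ refer to the variable $v$. Set
\begin{align*}
a=a[f]:=\frac{1}{4\pi|v|}*f,\qquad A[f]:=\frac{\mathbb P(v)}{8\pi|v|}*f.
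\end{align*}
The letter $A$ denotes $a[f]\,\Id$ when we discuss \eqref{eqn:iso}, and $A[f]$ when we discuss \eqref{eqn:Landau}. Since $\mathbb P(z)/|z|=D^2|z|$ and $\Delta|z|=2/|z|$, in both cases
\begin{align}\label{eqn:structure}
0\leq A[f]\leq A\leq a\,\Id,\qquad \dive A=\nabla a,\qquad-\Delta a=f.
\end{align}
Both equations then read $\cT f=\cL f$, where
\begin{align*}
\cL g:=\dive(A\nabla g-g\nabla a)=\tr(AD^2g)+fg.
\end{align*}
Finally, we put
\begin{align*}
F(t,x):=\|\vv^3f(t,x,\cdot)\|_{L^9(\R^3)}.
\end{align*}

The proof has two main ingredients. The first is the inequality
\begin{align}\label{eqn:nonlinear Hardy}
\int_{\R^3}f^{p+1}\;dv\leq\frac13\left(\frac{p+1}{p}\right)^2\int_{\R^3}a[f]|\nabla f^{p/2}|^2\;dv.
\end{align}
Without the factor $\frac13$ it is due to Gressman, Krieger, and Strain \cite{GKS}, and in that form it gives no monotonicity for any $p>1$. With the factor $\frac13$ it reaches $p_*\approx9.9$. For comparison, the exponent that is critical for the scaling $f\mapsto r^2f(r^2t,r^3x,rv)$ is $p=6$.

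These bounds do not say that $a[f]$ is bounded from above or from below, so the known regularity theory for kinetic equations does not apply. The second ingredient addresses this. If $\phi$ is supported in $\{|v|\leq1\}$, and $A\geq\lambda(t,x)\Id$ for $|v|\leq 2$, we show that
\begin{align*}
\iiint b(t,x)\,\phi^2\;dvdxdt\leq C\left(\iint b^7\lambda^{-3}\;dxdt\right)^{1/7}E(\phi)
\end{align*}
for every $b\geq0$. Here $E(\phi)$ is the quantity controlled by the usual energy estimate, and $C$ is a universal constant. This inequality and its variants are used three times: to propagate a weight in $v$, to bound all negative powers of $f$, and to run Moser's iteration.

\subsection{Short background on the inhomogeneous problem}

Global regularity for the homogeneous Landau--Coulomb equation was proved in \cite{GS}. For large smooth data depending on $x$ the question is open. Global smooth solutions of \eqref{eqn:Landau} are known in perturbative regimes, beginning with the work of Guo \cite{Guo}. Dependence on $x$ can change the answer: Bedrossian, Chen, Gualdani, Ji, Vicol, and Yang \cite{BCGJVY} constructed singularities for the inhomogeneous Landau equation with very hard potentials, $\gamma\in(\sqrt3,2]$.

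The large data theorems closest to Theorem \ref{thm:main} concern three other modifications of \eqref{eqn:Landau}. Imbert and Mouhot \cite{IM} treated a Fokker--Planck model that obeys a maximum principle. Gualdani, Guillen, Pavlovi\'c, Taskovi\'c, and Zamponi \cite{GGPTZ} treated the fuzzy Landau equation, in which collisions are delocalized in $x$. Golding and Henderson \cite{GH} treated the Landau--Fermi--Dirac equation, for which the exclusion principle bounds $f$ from the outset. In \eqref{eqn:iso} the collisions are local and the term $f^2$ is present in full. To our knowledge, Theorem \ref{thm:main} is the first large data regularity theorem for an inhomogeneous equation with both features.

There is also a well developed conditional theory for \eqref{eqn:Landau}, based on H\"older and Schauder estimates \cite{GIMV,HS} and on the spreading of mass \cite{HST19}. The resulting continuation criteria \cite{HST19,HST20,SS,GHS} all involve a supremum in $x$. Motivated by the Prodi--Serrin conditions of \cite{ABDL} for the homogeneous equation, Snelson and Solomon \cite{SS} asked for criteria in mixed norms $L^r_tL^q_xL^p_v$. Theorem \ref{thm:Landau} provides one in which all three exponents are finite.

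\subsection{Outline}
Section \ref{sec:isoperimetric} contains the proof of \eqref{eqn:nonlinear Hardy}, and Section \ref{sec:Lp} derives the $L^p$ bounds from it. The space-time inequalities are proved in Section \ref{sec:weighted}. In Section \ref{sec:velocities} we show that $F\in L^9$ for solutions of \eqref{eqn:iso}. Sections \ref{sec:ellipticity} and \ref{sec:Moser} turn the integrability of $F$ into an $L^\infty$ bound, for both equations. Section \ref{sec:existence} completes the proof of Theorem \ref{thm:main}.

\section{An isoperimetric substitute for Hardy's inequality}\label{sec:isoperimetric}

For indicator functions, the first inequality in the next lemma is an isoperimetric inequality of Banchoff and Pohl \cite{BP}. We prove it with a reflection, in the spirit of H\'elein's calibration \cite{Hel}. The second inequality is a symmetrization of the kind used in \cite{GKS}.

\begin{lemma}\label{lem:reflection}
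Let $f:\R^3\to(0,\infty)$ be measurable, and let $G\in C^1(\R^3)$ decay rapidly together with its gradient. Then
\begin{align*}
3\int_{\R^3}G^2\;dv\leq\iint_{\R^3\times\R^3}\frac{|\nabla G(v)||\nabla G(w)|}{4\pi|v-w|}\;dvdw\leq\int_{\R^3}a[f]\frac{|\nabla G|^2}{f}\;dv.
\end{align*}
\end{lemma}

\begin{proof}
Consider the matrix kernel
\begin{align*}
K(z):=\frac{2\mathbb P(z)-\Id}{4\pi|z|}=\frac{1}{4\pi}\left(2D^2|z|-\frac{\Id}{|z|}\right).
\end{align*}
Its distributional divergence is $3\nabla(4\pi|z|)^{-1}$. Hence $K*\nabla G=3\nabla a[G]$, and
\begin{align*}
\iint(K(v-w)\nabla G(w),\nabla G(v))\;dvdw=3\int(\nabla a[G],\nabla G)\;dv=3\int G^2\;dv.
\end{align*}
The matrix $2\mathbb P(z)-\Id$ is a reflection, so its norm is one. This gives the first inequality. For the second, integrate
\begin{align*}
2|\nabla G(v)||\nabla G(w)|\leq\frac{f(w)}{f(v)}|\nabla G(v)|^2+\frac{f(v)}{f(w)}|\nabla G(w)|^2
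\end{align*}
against the symmetric kernel $(8\pi|v-w|)^{-1}$.
\end{proof}

For a positive Schwartz function $f$ and $p>1$, the choice $G=f^{(p+1)/2}$ gives \eqref{eqn:nonlinear Hardy}.

This argument is special to the Coulomb kernel, for which the reaction term is local. It leaves the following question.

\begin{problem}
For $-3<\gamma<-2$, determine the largest $p$ such that the isotropic collision operator with kernel $|v-w|^{2+\gamma}$ dissipates the $L^p(\R^3)$ norm.
\end{problem}

The exponent obtained in \cite{GG22} drops below $1$ at $\gamma=-\frac52$, while at $\gamma=-3$ we are about to see that the answer is at least $5+2\sqrt6$.

\section{Propagation of $L^p$ bounds}\label{sec:Lp}

Both equations conserve $\int_\Omega f$, and from now on we assume that $f\not\equiv0$. We first record that vacuum disappears at once. The mechanism is the one found in \cite{HST19}, but we only need a qualitative statement.

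\begin{lemma}\label{lem:positivity}
A smooth solution of \eqref{eqn:iso} or \eqref{eqn:Landau} is strictly positive for $t>0$.
\end{lemma}

\begin{proof}
We have $\cT f\geq\tr(AD^2f)$. If $t>0$ and $f(t,x,\cdot)\not\equiv0$, then $A$ is positive definite near $\{(t,x)\}\times\R^3$. By Bony's strong maximum principle \cite{Bony}, zeros of $f$ propagate there along all $v$ directions. Hence
\begin{align}\label{eqn:all or nothing}
f(t,x,\cdot)\not\equiv0\quad\Longrightarrow\quad f(t,x,v)>0\text{ for all }v.
\end{align}
Fix $t_1>0$, and view $f$ as periodic in $x\in\R^3$. By conservation of mass, continuity, and \eqref{eqn:all or nothing}, there are $x_0$ and $r\in(0,\min\{1,t_1\})$ such that $f>0$ on $[t_1-r,t_1]\times\overline{B_r(x_0)}\times\R^3$. Let $K:=4\sup_{t\leq t_1}\tr A$, take $0<\tau<\min\{r,r^2/K\}$, and set $t_0:=t_1-\tau$. For any $v_0\in\R^3$, the function
\begin{align*}
\beta:=r^2-|x-x_0-(t-t_0)v|^2-|v-v_0|^2-K(t-t_0)
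\end{align*}
satisfies $\cT\beta=-K\leq\tr(AD^2\beta)$ on $[t_0,t_1]$, and it tends to $-\infty$ at infinity. For small $\varepsilon>0$ we have $f\geq\varepsilon\beta$ at time $t_0$, hence at time $t_1$. Thus $f(t_1,x_0+\tau v_0,v_0)>0$ for every $v_0$, and \eqref{eqn:all or nothing} finishes the proof.
\end{proof}

The energy estimates of Sections \ref{sec:Lp}--\ref{sec:Moser} all come from one identity. We write $|\xi|_A^2:=(A\xi,\xi)$, and
\begin{align*}
S(\phi):=\cT(\phi^2)-\cL(\phi^2),\qquad\text{so that}\qquad\frac{d}{dt}\int_\Omega\phi^2=\int_\Omega S(\phi).
\end{align*}

\begin{lemma}\label{lem:identity}
Let $p\neq0$ and $\phi^2=W(t,v)f^p$. On the set where $W>0$, define $X:=\nabla\log W$ and $Y:=2\nabla\phi/\phi$. Then
\begin{align*}
\frac{S(\phi)}{\phi^2}=(p-1)f-|Y|_A^2+\frac1p|Y-X|_A^2+\partial_t\log W-\tr(AD^2\log W).
\end{align*}
\end{lemma}

\begin{proof}
We have
\begin{align*}
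\phi^{-2}\,\cT(\phi^2)&=\partial_t\log W+p\left(\tr(AD^2\log f)+|\nabla\log f|_A^2+f\right),\\
\phi^{-2}\cL(\phi^2)&=\tr(AD^2\log W)+p\tr(AD^2\log f)+|Y|_A^2+f.
\end{align*}
Subtract, and use $p\nabla\log f=Y-X$.
\end{proof}

\begin{prop}\label{prop:Lp}
Every smooth solution of \eqref{eqn:iso} satisfies part (2) of Theorem \ref{thm:main} on its interval of existence.
\end{prop}

\begin{proof}
Let $p>1$. The bound $|\nabla f|^2\leq2f\sup|D^2f|$, valid for non-negative functions, shows that the integrals below converge. By Lemma \ref{lem:identity} with $W=1$, and by \eqref{eqn:nonlinear Hardy},
\begin{align*}
\frac{d}{dt}\int_\Omega f^p&=(p-1)\int_\Omega\left(f^{p+1}-\frac4pa|\nabla f^{p/2}|^2\right)\\
&\leq-(p-1)\left(\frac{12p}{(p+1)^2}-1\right)\int_\Omega f^{p+1}.
\end{align*}
The last parenthesis is positive for $1<p<p_*$ and vanishes at $p_*$. Let $y:=\int_\Omega f^p$. H\"older's inequality gives $y^p\leq\|\fin\|_{L^1}(\int_\Omega f^{p+1})^{p-1}$. For $p<p_*$ we obtain $y'\leq-c(p)\|\fin\|_{L^1}^{-1/(p-1)}y^{p/(p-1)}$, and the decay estimate follows by integration.
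\end{proof}

\section{Some weighted inequalities in space and time}\label{sec:weighted}

In this section $f$ is a smooth solution of either equation on $[0,T)$, and $J\subset[0,T)$ is a compact interval with $|J|\leq1$. The function $\phi\in C^2(J\times\Omega)$ decays rapidly in $v$, together with its first and second derivatives. All constants $C$ are universal. We define
\begin{align*}
E_J(\phi):=\sup_J\int_\Omega\phi^2+\int_J\int_\Omega\left(|\nabla\phi|_A^2+a\vv^{-2}\phi^2+|S(\phi)|\right).
\end{align*}
A one-sided bound on $S(\phi)$ is enough to estimate this quantity.

\begin{lemma}\label{lem:energy}
If $S(\phi)\leq-|\nabla\phi|_A^2+U\phi^2$ for some function $U\geq0$, then
\begin{align*}
E_J(\phi)\leq C\int_\Omega\phi^2(\min J)+C\int_J\int_\Omega(U+a\vv^{-2})\phi^2.
\end{align*}
\end{lemma}

\begin{proof}
Integrating the hypothesis bounds the supremum and the gradient term. For the last term, use $|S(\phi)|\leq2U\phi^2-S(\phi)$ and $-\int_J\int_\Omega S(\phi)\leq\int_\Omega\phi^2(\min J)$.
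\end{proof}

The gain of integrability in $x$ will come from the following theorem of Serre. It is \cite[Theorem 2.3]{Serre} in dimension four, applied in a large ball.

\begin{theorem}\label{thm:Serre}
Let $M$ be a bounded, compactly supported, measurable field of symmetric positive semi-definite $4\times4$ matrices on $\R^4$. If its row-wise divergence $\Dive M$ is a measure with finite total mass $\|\Dive M\|$, then
\begin{align*}
\int_{\R^4}(\det M)^{1/3}\leq C\|\Dive M\|^{4/3}.
\end{align*}
\end{theorem}

Serre applied this to the mass-momentum tensor of a kinetic density. We apply it to that of $\phi^2$, and bound the determinant from below by the uncertainty principle.

For $R\geq1$ let $\chi(v):=\chi_1(v/R)$, where $\chi_1\in C_c^\infty(B_2;[0,1])$ is fixed and equals one on $B_1$. Let $\ell(t,x,v)$ be the smallest eigenvalue of $A$. We introduce three functions of $(t,x)$:
\begin{align*}
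\rho:=\int_{\R^3}(\chi\phi)^2\;dv,\qquad I:=\int_{\R^3}|\nabla(\chi\phi)|^2\;dv,\qquad\lambda_R:=\inf_{v\in B_{2R}}\ell.
\end{align*}
By Lemma \ref{lem:positivity}, $\lambda_R>0$ for $t>0$. We set $\rho^{7/3}/I=0$ where $\rho=0$.

\begin{prop}\label{prop:dispersion}
For every $R\geq1$,
\begin{align*}
\int_J\int_{\T^3}\lambda_RI\leq CE_J(\phi),\qquad\int_J\int_{\T^3}\frac{\rho^{7/3}}{I}\leq CR^{8/3}E_J(\phi)^{4/3}.
\end{align*}
\end{prop}

\begin{proof}
The first bound holds because $\lambda_R\Id\leq A\leq a\,\Id$ on $B_{2R}$ and $|\nabla\chi|\leq C\vv^{-1}$. For the second, let $\xi:=(1,v)\in\R^4$ and
\begin{align*}
M_0(t,x):=\int_{\R^3}(\chi\phi)^2\,\xi\otimes\xi\;dv,\qquad M:=\mathbf 1_J(t)\zeta(x)M_0(t,x).
\end{align*}
Here $\zeta\in C_c^\infty(\R^3)$ is non-negative and equals one on a period cell.

Where $\rho>0$, let $\bar v:=\rho^{-1}\int(\chi\phi)^2v\,dv$. Then $\det M_0=\rho\det\Theta$, where
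\begin{align*}
\Theta:=\int_{\R^3}(\chi\phi)^2(v-\bar v)\otimes(v-\bar v)\;dv.
\end{align*}
For a unit vector $e$, integration by parts gives
\begin{align*}
\rho=-2\int_{\R^3}(e,v-\bar v)\,\chi\phi\,\partial_e(\chi\phi)\;dv\leq2(\Theta e,e)^{1/2}I^{1/2}.
\end{align*}
Every eigenvalue of $\Theta$ is thus at least $\rho^2/(4I)$, and $(\det M_0)^{1/3}\geq\rho^{7/3}/(4I)$. In view of Theorem \ref{thm:Serre}, it remains to show that $\|\Dive M\|\leq CR^2E_J(\phi)$.

Since $|M_0|\leq CR^2\rho$, the terms in which the derivative falls on $\mathbf 1_J\zeta$ have mass at most $CR^2\sup_J\int_\Omega\phi^2$. The components of $\Dive M_0$ are $\int\eta\,\cT(\phi^2)\,dv$, with $\eta=\chi^2$ or $\eta=\chi^2v_i$. Using $\nabla a=\dive A$ and integrating by parts, we find
\begin{align*}
\int_{\R^3}\eta\,\cT(\phi^2)\;dv=\int_{\R^3}\left(\eta S(\phi)-4\phi(A\nabla\phi,\nabla\eta)-\phi^2\tr(AD^2\eta)\right)dv.
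\end{align*}
Now $|\eta|+\vv|\nabla\eta|+\vv^2|D^2\eta|\leq CR$ and $A\leq a\,\Id$. Therefore
\begin{align*}
|\Dive M_0|\leq CR\int_{\R^3}\left(|S(\phi)|+|\nabla\phi|_A^2+a\vv^{-2}\phi^2\right)dv,
\end{align*}
and we conclude by integrating in $(t,x)$.
\end{proof}

The proposition yields a Poincar\'e inequality and a Sobolev inequality. They will play the roles that the $\varepsilon$-Poincar\'e and weighted Sobolev inequalities play in \cite{GG19,GG22}.

\begin{cor}\label{cor:Poincare}
For $R\geq1$, $q\geq7$, and measurable $b(t,x)\geq0$,
\begin{align*}
\int_J\int_{\T^3\times B_R}b\,\phi^2\leq C\left(R^8\int_J\int_{\T^3}b^q\lambda_R^{-3}\right)^{1/q}E_J(\phi).
\end{align*}
\end{cor}

\begin{proof}
Apply H\"older's inequality in $(t,x)$ to
\begin{align*}
b\rho=(b^q\lambda_R^{-3})^{1/q}\,(\rho^{7/3}/I)^{3/q}\,(\lambda_RI)^{3/q}\,\rho^{1-7/q}.
\end{align*}
Then use Proposition \ref{prop:dispersion} and $\int_J\int_{\T^3}\rho\leq E_J(\phi)$.
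\end{proof}

\begin{cor}\label{cor:Sobolev}
For $R\geq1$,
\begin{align*}
\int_J\int_{\T^3\times B_R}\lambda_R^{3/5}|\phi|^{34/15}\leq CR^{16/15}E_J(\phi)^{17/15}.
\end{align*}
\end{cor}

\begin{proof}
The inequalities of H\"older and Sobolev in $v$ give $\int|\chi\phi|^{34/15}dv\leq C\rho^{14/15}I^{1/5}$. Since
\begin{align*}
\lambda_R^{3/5}\rho^{14/15}I^{1/5}=(\rho^{7/3}/I)^{2/5}(\lambda_RI)^{3/5},
\end{align*}
the result follows from H\"older's inequality and Proposition \ref{prop:dispersion}.
\end{proof}

\section{Controlling large velocities}\label{sec:velocities}

Unweighted $L^p$ norms give no useful control of the contribution of fast particles to $a[f]$. We now add a weight to the $L^8$ estimate. Here and in Section \ref{sec:Moser} we partition $\R^3$ into the shells
\begin{align*}
\Sigma_R:=\{v:R/2\leq\vv<R\}\subset B_R,\qquad R=2,4,8,\ldots
\end{align*}

\begin{prop}\label{prop:weights}
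There is a universal $C$ such that every smooth solution of \eqref{eqn:iso} on $[0,T)$ satisfies
\begin{align*}
\int_0^T\int_{\T^3}F^9\;dxdt\leq C\exp\left(C(1+\|\fin\|_{L^4(\Omega)}^4)T\right)\int_\Omega\vv^{27}\fin^8.
\end{align*}
\end{prop}

\begin{proof}
Take $\phi^2=\vv^{27}f^8$, so that $\int f\phi^2\,dv=F^9$. Set
\begin{align*}
D:=\int_{\R^3}a|\nabla\phi|^2\;dv,\qquad P:=\int_{\R^3}a\vv^{-2}\phi^2\;dv.
\end{align*}
By Lemma \ref{lem:identity} and Young's inequality,
\begin{align*}
\left|S(\phi)-7f\phi^2+\tfrac72a|\nabla\phi|^2\right|\leq\tfrac14a|\nabla\phi|^2+Ca\vv^{-2}\phi^2.
\end{align*}
Next we apply Lemma \ref{lem:reflection} to $G=f^{1/2}\phi$. We have $f^{-1/2}\nabla G=\frac98\nabla\phi-\frac1{16}\phi X$, with $|X|\leq27\vv^{-1}$. Since $\frac13(\frac98)^2<\frac37$, this gives
\begin{align*}
F^9\leq\tfrac37D+CP.
\end{align*}
Consequently $\int S(\phi)\,dv\leq-\frac14D+CP$ and $\int|S(\phi)|\,dv\leq C(D+P)$. For $J$ as in Section \ref{sec:weighted}, we obtain
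\begin{align}\label{eqn:weighted energy}
E_J(\phi)+\int_J\int_{\T^3}F^9\leq C\int_\Omega\phi^2(\min J)+C\int_J\int_{\T^3}P.
\end{align}

To estimate $P$, fix a power of two $L\geq2$. For $v\in\Sigma_R$ we split
\begin{align*}
a=a[f_R]+\sum_{R'>LR}a[f\mathbf 1_{\Sigma_{R'}}],\qquad f_R:=f\mathbf 1_{\{\vv<LR\}},
\end{align*}
and we write $P=P_1+P_2$ accordingly.

We begin with $P_2$. Let $F_R:=\|\vv^3f\|_{L^9(\Sigma_R)}$. If $v\in\Sigma_R$, $w\in\Sigma_{R'}$ and $R'>LR$, then $|v-w|\geq R'/4$. H\"older's inequality gives
\begin{align*}
a[f\mathbf 1_{\Sigma_{R'}}](v)\leq C(R')^{-4/3}F_{R'},\qquad\int_{\Sigma_R}\vv^{-2}\phi^2\;dv\leq CR^{4/3}F_R^8.
\end{align*}
Hence
\begin{align}\label{eqn:P2}
P_2\leq C\sum_R\sum_{R'>LR}(R/R')^{4/3}(F_{R'}^9+F_R^9)\leq CL^{-4/3}F^9.
\end{align}

For $P_1$, let $\mu:=\int f_R\,dv$. Splitting the convolution at distance $s$ gives $a[f_R]\leq C\mu s^{-1}+Cs^{3/4}\|f_R\|_{L^{12/5}_v}$. We optimize in $s$ and use H\"older's inequality on $B_{LR}$ to get
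\begin{align*}
\|a[f_R]\|_{L^\infty_v}^7\leq C\mu^3\|f_R\|_{L^{12/5}_v}^4\leq C\mu^3(LR)^2\|f\|_{L^4_v}^4.
\end{align*}
The same mass $\mu$ produces ellipticity, since $\lambda_R=\inf_{B_{2R}}a\geq c\mu/(LR)$. So the function $b:=4R^{-2}\|a[f_R]\|_{L^\infty_v}$ satisfies
\begin{align*}
R^8b^7\lambda_R^{-3}\leq CL^5R^{-1}\|f\|_{L^4_v}^4.
\end{align*}
We apply Corollary \ref{cor:Poincare} with $q=7$, use Proposition \ref{prop:Lp} with $p=4$, and sum over $R$. The result is
\begin{align}\label{eqn:P1}
\int_J\int_{\T^3}P_1\leq C\left(L^5|J|\,\|\fin\|_{L^4(\Omega)}^4\right)^{1/7}E_J(\phi).
\end{align}

Choose a universal $L$ so large that \eqref{eqn:P2} can be absorbed in the left hand side of \eqref{eqn:weighted energy}. Then \eqref{eqn:P1} can be absorbed too, provided $|J|\leq c(1+\|\fin\|_{L^4}^4)^{-1}$. For such $J$ the left hand side of \eqref{eqn:weighted energy} is at most $C\int_\Omega\phi^2(\min J)$. Iterating over consecutive intervals proves the proposition.
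\end{proof}

\section{Controlling the ellipticity}\label{sec:ellipticity}

In this section and the next, $T<\infty$ and $f$ is a smooth solution on $[0,T)$ of either equation. We assume that
\begin{align}\label{eqn:standing}
F\in L^9((0,T)\times\T^3)\ \text{ for \eqref{eqn:iso}},\qquad F\in L^{16}((0,T)\times\T^3)\ \text{ for \eqref{eqn:Landau}}.
\end{align}
For \eqref{eqn:iso} this always holds, by Proposition \ref{prop:weights}. For \eqref{eqn:Landau} it is \eqref{eqn:criterion}. We fix $t_0\in(0,T)$ with $T-t_0\leq1$.

The first lemma says that $A$ can be very degenerate only where $a$ is small or $F$ is large. Its constants are universal.

\begin{lemma}\label{lem:coefficients}
Let $\bar a(t,x):=\sup_{v\in B_2}a$. Then $a\leq CF\vv^{-1}$ for all $v$, and
\begin{align}\label{eqn:coefficients}
\ell\geq c\,a^{17/8}F^{-9/8}\ \text{ in }B_2,\qquad\lambda_1\geq c\,\bar a^{17/5}F^{-12/5}.
\end{align}
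\end{lemma}

\begin{proof}
For any measurable $\Gamma\subset\R^3$, H\"older's inequality gives
\begin{align}\label{eqn:Holder on sets}
a[f\mathbf 1_\Gamma](v)\leq F\left(\int_\Gamma\langle w\rangle^{-27/8}|v-w|^{-9/8}\;dw\right)^{8/9}.
\end{align}
The upper bound is the case $\Gamma=\R^3$.

Let $v\in B_2$, let $e$ be a unit vector, and let $0<\sigma\leq1$. For the cone $\Gamma=\{w:|(v-w)\times e|\leq\sigma|v-w|\}$, the right hand side of \eqref{eqn:Holder on sets} is at most $CF\sigma^{16/9}$. This is at most $a(v)/2$ if we take $\sigma^2=c(a(v)/F)^{9/8}$. Outside the cone $(\mathbb P(v-w)e,e)\geq\sigma^2$, so $(A[f]e,e)\geq\sigma^2a(v)/4$. By \eqref{eqn:structure}, this proves the bound on $\ell$.

Now let $v,v'\in B_2$ and $0<s\leq1$. If $|v-w|\geq s$, then $|v'-w|\leq5|v-w|/s$. Together with \eqref{eqn:Holder on sets} for $\Gamma=B_s(v)$, this gives $a(v)\leq CFs^{5/3}+5a(v')/s$. With $s=c(a(v')/F)^{3/8}$ we get $a(v)\leq Ca(v')^{5/8}F^{3/8}$. Therefore $\inf_{B_2}a\geq c\,\bar a^{8/5}F^{-3/5}$, and the bound on $\lambda_1$ follows from the bound on $\ell$.
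\end{proof}

We use this to estimate negative powers of $f$. The point is that the estimate is linear, and needs no prior lower bound on $A$.

\begin{prop}\label{prop:negative powers}
For every $r\geq1$,
\begin{align*}
\sup_{t_0\leq t<T}\int_{\T^3\times B_{1/2}}f^{-r}\;dvdx<\infty.
\end{align*}
\end{prop}

\begin{proof}
Let
\begin{align*}
\psi:=\left(1-|v|^2-\tfrac12(t-t_0)\right)_+,\qquad n:=2r+4,\qquad\phi:=\psi^{n/2}f^{-r/2}.
\end{align*}
By Lemma \ref{lem:positivity}, $\phi$ is $C^2$ on $[t_0,T)\times\Omega$. It vanishes for $|v|\geq1$, and $\psi\geq\frac14$ in $B_{1/2}$.

We apply Lemma \ref{lem:identity} with $p=-r$ and $W=\psi^n$. Here $X=-2nv/\psi$ and $D^2\log W=-2n\psi^{-1}\Id-X\otimes X/n$, so
\begin{align*}
\frac{S(\phi)}{\phi^2}\leq-|Y|_A^2-\frac1r|Y-X|_A^2+\frac1n|X|_A^2+\frac n\psi\left(2\tr A-\frac12\right).
\end{align*}
By Cauchy--Schwarz, $\frac12|Y|_A^2+\frac1r|Y-X|_A^2\geq\frac1{r+2}|X|_A^2=\frac2n|X|_A^2$. Hence
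\begin{align*}
S(\phi)\leq-2|\nabla\phi|_A^2+n\phi^2\left[\frac{2\tr A-\frac12}{\psi}-\frac{4\ell|v|^2}{\psi^2}\right].
\end{align*}
The bracket is non-positive where $\tr A\leq\frac14$. For $|v|\geq\frac12$ it is at most $(\tr A)^2/\ell$, by Young's inequality. For $|v|\leq\frac12$ it is at most $8\tr A\leq3(\tr A)^2/\ell$. Thus Lemma \ref{lem:energy} applies with $U=3nb$, where
\begin{align*}
b(t,x):=\sup_{v\in B_1}\frac{(\tr A)^2}{\ell}\mathbf 1_{\{\tr A>1/4\}}.
\end{align*}
For compact intervals $J\subset[t_0,T)$ it gives
\begin{align}\label{eqn:negative energy}
E_J(\phi)\leq C\int_\Omega\phi^2(\min J)+Cn\int_J\int_{\T^3\times B_1}(\bar a+b)\phi^2.
\end{align}

By Lemma \ref{lem:coefficients},
\begin{align*}
\bar a^{11}\lambda_1^{-3}\leq C\bar a^{4/5}F^{36/5}\leq CF^8.
\end{align*}
For \eqref{eqn:iso} we have $b\leq9\bar a$. For \eqref{eqn:Landau} we have $\tr A=a$. Where $b\neq0$, \eqref{eqn:coefficients} then gives $b\leq CF^{9/8}$ and $\lambda_1\geq cF^{-12/5}$, so that
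\begin{align*}
b^7\lambda_1^{-3}\leq CF^{\frac{63}{8}+\frac{36}{5}}\leq C(1+F^{16}).
\end{align*}
We apply Corollary \ref{cor:Poincare} with $R=1$, taking $q=11$ for $\bar a$ and, in the case of \eqref{eqn:Landau}, $q=7$ for $b$. By \eqref{eqn:standing} and the absolute continuity of the integral, there is $\delta>0$ such that the last term in \eqref{eqn:negative energy} is at most $\frac12E_J(\phi)$ whenever $|J|\leq\delta$. For such intervals $E_J(\phi)\leq C\int_\Omega\phi^2(\min J)$. Any $t<T$ is reached from $t_0$ in at most $1+1/\delta$ steps, which proves the proposition.
\end{proof}

\begin{cor}\label{cor:lower bound}
The function $N(t,x):=\int_{B_{1/2}}f^{-1}dv$ belongs to $L^r((t_0,T)\times\T^3)$ for every $r<\infty$, and $\lambda_R^{-1}\leq CR^3N$ for every $R\geq1$.
\end{cor}

\begin{proof}
The integrability follows from Proposition \ref{prop:negative powers} and Jensen's inequality. For a unit vector $e$, \eqref{eqn:structure} and Cauchy--Schwarz give
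\begin{align*}
(Ae,e)\geq\frac{c}{\vv^3}\int_{B_{1/2}}f(w)|(v-w)\times e|^2dw\geq\frac{c}{\vv^3N}\left(\int_{B_{1/2}}|(v-w)\times e|\,dw\right)^2.
\end{align*}
The last integrand is the distance from $w$ to a line, so its integral is bounded below by a universal constant.
\end{proof}

\section{Moser's iteration}\label{sec:Moser}

We keep the assumptions of Section \ref{sec:ellipticity}. Constants may now depend on $f$, $t_0$ and $T$, but not on the compact interval $J\subset[t_0,T)$ or on the exponent $p$ below. The iteration is carried out with respect to the weight
\begin{align*}
V:=f+a\vv^{-2}.
\end{align*}

\begin{lemma}\label{lem:gain}
There are $\kappa>1$ and $C$ such that, for all $\phi$ as in Section \ref{sec:weighted},
\begin{align*}
\int_J\int_\Omega V|\phi|^{2\kappa}\leq CE_J(\phi)^\kappa.
\end{align*}
\end{lemma}

\begin{proof}
Fix $s\in(\frac{17}2,9)$. Let $\theta:=1-\frac1s$ and $\kappa:=\frac{17}{15}\theta$, so that $\kappa>1$. The definition of $F$ and Lemma \ref{lem:coefficients} give $\int_{\Sigma_R}V^sdv\leq CR^{3-3s}F^s$. By H\"older's inequality and Corollaries \ref{cor:Sobolev} and \ref{cor:lower bound},
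\begin{align*}
&\int_J\int_{\T^3\times\Sigma_R}V|\phi|^{2\kappa}\\
&\qquad\leq\left(\int_J\int_{\T^3\times\Sigma_R}\lambda_R^{3/5}|\phi|^{34/15}\right)^\theta\left(\int_J\int_{\T^3\times\Sigma_R}V^s\lambda_R^{-\frac35(s-1)}\right)^{1/s}\\
&\qquad\leq CR^{(\frac{16}{15}+\frac95-3)\theta}\,E_J(\phi)^\kappa\left(\int_{t_0}^T\int_{\T^3}F^sN^{\frac35(s-1)}\right)^{1/s}.
\end{align*}
The last integral is finite, because $F\in L^9$, $s<9$, and $N$ lies in every $L^r$. The exponent of $R$ equals $-\frac2{15}\theta<0$, so we may sum over the shells.
\end{proof}

\begin{prop}\label{prop:bounded}
For every $m$, the function $\vv^mf$ is bounded on $[0,T)\times\Omega$.
\end{prop}

\begin{proof}
Let $h:=\vv^3f$, $p\geq8$, and $\phi:=h^{p/2}$. In Lemma \ref{lem:identity} we have $W=\vv^{3p}$, so $|X|\leq3p\vv^{-1}$ and $|D^2\log W|\leq Cp\vv^{-2}$. Using $|Y-X|_A^2\leq2|Y|_A^2+2|X|_A^2$, we obtain
\begin{align*}
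S(\phi)\leq-|\nabla\phi|_A^2+CpV\phi^2.
\end{align*}
Take $J=[t_0,t_1]$ with $t_1<T$, and define
\begin{align*}
H:=\|h(t_0)\|_{L^1(\Omega)}+\|h(t_0)\|_{L^\infty(\Omega)},\qquad Z_p:=\max\left\{H,\Big(\int_J\int_\Omega Vh^p\Big)^{1/p}\right\}.
\end{align*}
Lemma \ref{lem:energy} gives $E_J(\phi)\leq CpZ_p^p$. Lemma \ref{lem:gain} then gives
\begin{align*}
Z_{\kappa p}\leq(Cp)^{1/p}Z_p.
\end{align*}
We iterate along $p_j=8\kappa^j$. Since $\prod_j(Cp_j)^{1/p_j}$ converges and $V>0$, we get $\sup_{J\times\Omega}h\leq CZ_8$. Moreover, by Lemma \ref{lem:coefficients},
\begin{align*}
\int_{\R^3}Vh^8\;dv\leq F^9+CF\int_{\R^3}\vv^{-3}h^8\;dv\leq CF^9.
\end{align*}
So $Z_8$ is bounded independently of $t_1$, and $h$ is bounded on $[0,T)\times\Omega$.

In particular $f$ and $A$ are bounded. For every $m$ there is then a $K$ such that $e^{Kt}\vv^{-m}$ is a supersolution of the linear equation $\cT g=\tr(AD^2g)+fg$. The comparison principle finishes the proof.
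\end{proof}

In the case of \eqref{eqn:Landau}, Proposition \ref{prop:bounded} is Theorem \ref{thm:Landau}.

\section{Existence and higher regularity}\label{sec:existence}

It remains to construct local solutions of \eqref{eqn:iso} and to show that Proposition \ref{prop:bounded} allows us to continue them. The methods are the standard ones for the Landau equation \cite{HST19,HS}. We give the arguments because those papers do not cover \eqref{eqn:iso}. Below, $\partial^\alpha$ denotes a derivative in $(x,v)$.

\begin{lemma}\label{lem:local}
For every non-negative $\fin\in\mathcal S$, equation \eqref{eqn:iso} has a smooth solution on some interval $[0,T_0)$ with $f(0)=\fin$. Two smooth solutions with the same datum agree as long as both exist.
\end{lemma}

\begin{proof}
Let $\|u\|_{n,m}^2:=\sum_{|\alpha|\leq n}\|\vv^m\partial^\alpha u\|_{L^2(\Omega)}^2$. For non-negative $g\in C^\infty([0,T_0];\mathcal S)$, consider the linear equation
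\begin{align}\label{eqn:linear}
\cT u=a[g]\Delta u+gu.
\end{align}
We claim that, for $n\geq8$, $m\geq2$ and $n':=\lfloor n/2\rfloor+4$,
\begin{align}\label{eqn:tame}
\frac{d}{dt}\|u\|_{n,m}\leq C(n,m)\big((1+\|g\|_{n',2})\|u\|_{n,m}+\|g\|_{n,2}\|u\|_{n',m}\big).
\end{align}

Note first that $\|a[g]\|_{L^\infty_v}\leq C\|\vv^2g\|_{L^2_v}$, and that $a[\cdot]$ commutes with derivatives. Apply $\partial^\alpha$ to \eqref{eqn:linear}, and test with $\omega\partial^\alpha u$, where $\omega=\vv^{2m}$. The commutator $[\cT,\partial^\alpha]u$ is a combination of derivatives of $u$ of order $|\alpha|$, with constant coefficients. The diffusion produces the terms $\partial^\beta a[g]\,\Delta\partial^{\alpha-\beta}u$. For $|\beta|=0$ and $|\beta|=1$ we set $z=\partial^{\alpha-\beta}u$ and use, respectively,
\begin{align*}
\int_\Omega\omega a[g]\,z\Delta z&\leq\frac12\int_\Omega\Delta(\omega a[g])z^2,\\
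\int_\Omega\omega\,\partial^\beta a[g]\,\partial^\beta z\,\Delta z&=\frac12\int_\Omega\partial^\beta(\omega\partial^\beta a[g])|\nabla z|^2-\int_\Omega(\nabla(\omega\partial^\beta a[g]),\nabla z)\,\partial^\beta z.
\end{align*}
Both right hand sides are at most $C\|g\|_{4,2}\|u\|_{n,m}^2$, since $H^2(\T^3)\subset L^\infty$. For $2\leq|\beta|\leq n/2$ we bound $\partial^\beta a[g]$ in $L^\infty$. For $|\beta|>n/2$ we bound it in $L^2_xL^\infty_v$, and we bound $\vv^m\Delta\partial^{\alpha-\beta}u$ in $L^\infty_xL^2_v$. In $\partial^\alpha(gu)$ we bound the factor with fewer derivatives in $L^\infty$, using $H^4(\Omega)\subset L^\infty$. This proves \eqref{eqn:tame}.

The same estimate holds uniformly in $\varepsilon\in(0,1)$ if we add $\varepsilon\Delta_{x,v}u$ to \eqref{eqn:linear} and replace the transport velocity by $\chi_1(\varepsilon v)v$. Letting $\varepsilon\to0$ in these uniformly parabolic problems, we obtain a non-negative solution $u\in C^\infty([0,T_0];\mathcal S)$ of \eqref{eqn:linear} with $u(0)=\fin$.

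Set $f_0:=\fin$, and let $f_{k+1}$ be this solution for $g=f_k$. When $n=8$ we have $n'=8$, so \eqref{eqn:tame} gives $\|f_k\|_{8,2}\leq2\|\fin\|_{8,2}$ for all $k$ if $T_0$ is small. It then bounds $\|f_k\|_{8,m}$ for every $m$. When $n\geq9$ we have $n'<n$. By induction on $n$, the norms $y_k:=\|f_k\|_{n,m}$ satisfy $y_{k+1}'\leq C(y_k+y_{k+1})$, and hence $y_k\leq e^{2Ct}\|\fin\|_{n,m}$. Finally, the computation for $\beta=0$, applied to differences, gives
\begin{align*}
\frac{d}{dt}\|f_{k+1}-f_k\|_{0,2}\leq C\big(\|f_{k+1}-f_k\|_{0,2}+\|f_k-f_{k-1}\|_{0,2}\big).
\end{align*}
So $f_k$ converges in this norm, and by interpolation in $C([0,T_0];\mathcal S)$. The limit is a smooth solution. The same estimate for differences proves uniqueness.
\end{proof}

For the continuation we quote two linear estimates. Let $Q_r:=(-r^2,0]\times B_{r^3}\times B_r$. Suppose that $u$ is smooth and that $\cT u=k\Delta u+s$ in $Q_1$, where $\Lambda^{-1}\leq k\leq\Lambda$ and $|\nabla k|\leq\Lambda$. The H\"older estimate of Golse, Imbert, Mouhot, and Vasseur \cite{GIMV} gives $\theta(\Lambda)>0$ such that
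\begin{align}\label{eqn:Holder}
\|u\|_{C^\theta(Q_{1/2})}\leq C(\Lambda)\big(\|u\|_{L^\infty(Q_1)}+\|s\|_{L^\infty(Q_1)}\big).
\end{align}
If also $\|k\|_{C^\sigma(Q_1)}\leq\Lambda$ for some $\sigma\in(0,1)$, then the Schauder estimate \cite{HS,IM} gives
\begin{align}\label{eqn:Schauder}
\|D^2u\|_{C^{\sigma/3}(Q_{1/2})}\leq C(\Lambda,\sigma)\big(\|u\|_{L^\infty(Q_1)}+\|s\|_{C^\sigma(Q_1)}\big).
\end{align}
All H\"older norms here are Euclidean in $(t,x,v)$, which accounts for the exponent $\sigma/3$.

\begin{lemma}\label{lem:continuation}
If $f$ is a smooth solution of \eqref{eqn:iso} on $[0,T)$ and $T<\infty$, then $f(t)$ converges in $\mathcal S$ as $t\to T$.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the set of $u\in C^\infty([0,T);\mathcal S)$ such that $\vv^mu$ is bounded on $[0,T)\times\Omega$ for every $m$. Let $\mathcal H$ be the set of $u\in\mathcal B$ that are uniformly H\"older continuous there, with some exponent. If $u\in\mathcal H$, then by interpolation every $\vv^mu$ is uniformly H\"older continuous with half that exponent. Hence $a[u]$ is bounded and uniformly H\"older continuous.

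By Propositions \ref{prop:weights} and \ref{prop:bounded}, $f\in\mathcal B$. Thus $a\leq C\vv^{-1}$ and $|\nabla a|\leq C\vv^{-2}$. The function $\beta=(1-|v|^2)_+^3$ satisfies $\Delta\beta\geq-C\beta$. By Lemma \ref{lem:positivity} and comparison, $f\geq\varepsilon e^{-Kt}\beta$ for $t\geq T/4$, for some $\varepsilon,K>0$. So $a\geq c\vv^{-1}$ for these times.

Suppose that $u\in\mathcal B$ solves $\cT u=a\Delta u+s$. We claim that
\begin{align}\label{eqn:two implications}
s\in\mathcal B\ \Longrightarrow\ u\in\mathcal H,\qquad\qquad s,f\in\mathcal H\ \Longrightarrow\ \Delta u\in\mathcal H.
\end{align}
Given a point $(t_1,x_1,v_1)$ with $t_1\geq T/2$, let $\delta:=\langle v_1\rangle^{-1/2}$ and $r:=c\langle v_1\rangle^{-j}$. Consider on $Q_1$ the function
\begin{align*}
u(t_1+r^2t,\;x_1+r^2tv_1+\delta r^3x,\;v_1+\delta rv).
\end{align*}
It solves an equation of the form quoted above, with $k=\delta^{-2}a$ and with $\Lambda$ independent of the point. If $f\in\mathcal H$ and $j$ is fixed large enough, the H\"older norm of $k$ is bounded uniformly as well. We apply \eqref{eqn:Holder} or \eqref{eqn:Schauder} and undo the change of variables. This costs a fixed power of $\langle v_1\rangle$, which is absorbed by the decay of $u$ and $s$. This proves \eqref{eqn:two implications}.

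We now show by induction on $n=|\alpha|$ that $\partial^\alpha f$ and $\Delta\partial^\alpha f$ belong to $\mathcal H$. For $n=0$, apply \eqref{eqn:two implications} with $u=f$ and $s=f^2$. For $n\geq1$, the functions $u_\alpha:=\partial^\alpha f$ solve $\cT u_\alpha=a\Delta u_\alpha+s_\alpha$, where
\begin{align*}
s_\alpha&=a[u_\alpha]\Delta f+2fu_\alpha+[\cT,\partial^\alpha]f\\
&\qquad+\sum_{0<\beta<\alpha}\binom\alpha\beta\left(a[\partial^\beta f]\,\Delta\partial^{\alpha-\beta}f+\partial^\beta f\,\partial^{\alpha-\beta}f\right).
\end{align*}
The sum belongs to $\mathcal H$ by the induction hypothesis. The other terms are linear in the derivatives of order $n$. For $m\geq4$, let $y(t):=\max_{|\alpha|=n}\|\vv^mu_\alpha(t)\|_{L^\infty}$. Then $\vv^m|s_\alpha|\leq C(1+y)$, and the maximum principle gives $y(t)\leq C+C\int_0^t(1+y)$. By Gr\"onwall's lemma, $u_\alpha$ and $s_\alpha$ belong to $\mathcal B$. The first implication in \eqref{eqn:two implications} gives $u_\alpha\in\mathcal H$ for all $|\alpha|=n$. Then $s_\alpha\in\mathcal H$, and the second implication gives $\Delta u_\alpha\in\mathcal H$.

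Therefore $f(t)$ stays bounded in $\mathcal S$. By the equation so does $\partial_tf(t)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:local} there is a unique smooth solution on a maximal interval $[0,T)$. If $T$ were finite, Lemma \ref{lem:continuation} would provide a non-negative limit $f(T)\in\mathcal S$, and Lemma \ref{lem:local} would extend the solution past $T$. Hence $T=\infty$, which is part (1). Part (2) is Proposition \ref{prop:Lp}.
\end{proof}

\end{document}
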